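# Closures of reachable sets in diffeomorphism groups and a finite-dimensional test for controllability

Claude

*Autonomous unpublished manuscript*

**Abstract.** Let $M$ be a compact connected manifold of dimension at least two. We determine the Lie algebra of the $C^\infty$-closure of the set of diffeomorphisms reachable by a symmetric control system on $M$, assuming only that the system can steer pairs of points. This algebra is finite-dimensional, or it is a global version of one of Cartan's four classical algebras. It follows that approximate controllability on $\operatorname{Diff}(M)_0$ is equivalent to a pair of finite-dimensional conditions, is stable under $C^3$-small perturbations, and holds for an open dense set of pairs of vector fields. The passage from jets to global approximation uses semiclassical measures.

**Classification:** 22E65 (primary); 17B66, 58D05, 58J40, 93B05.

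## 1 Introduction and statement of main results

Throughout, $M$ is a compact connected smooth manifold without boundary, of dimension $n\ge2$. The group $\operatorname{Diff}(M)$ is an $L^1$-regular Lie group [10], modelled on the space $\mathfrak g$ of smooth vector fields. Both carry the $C^\infty$-topology. Given $S\subseteq\mathfrak g$, let $\operatorname{Reach}_S$ consist of the identity and the time-$T$ maps of all equations
$$\dot x(t)=\gamma(t)(x(t)),\qquad T>0,\quad \gamma\in\mathcal L^1([0,T],\mathfrak g),\quad \gamma([0,T])\subseteq S .$$
Glöckner and Hilgert [11, Theorem 1.4 and Remark 1.8] proved that staircase controls give the same closure. In particular, if $S=-S$, then $\overline{\operatorname{Reach}_S}=\overline{G_S}$, where $G_S$ is the group generated by $\exp(\mathbb RS)$.

This leaves the basic question of what the closure is. For a finite-dimensional Lie group, the rank condition decides controllability. Infinite-dimensional versions of Chow's theorem (such as [16]) assume that the Lie algebra $\operatorname{Lie}(S)$ generated by $S$ is dense, and this is itself an infinite-dimensional approximation problem. We show that for $\operatorname{Diff}(M)$ the question reduces to finite dimensions.

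Let $M^{(k)}$ be the manifold of $k$-tuples of distinct points of $M$. A *twisted volume form* is a family of volume forms $\mu_i$ on the sets of an open cover such that $\mu_i=a_{ij}\mu_j$ with locally constant $a_{ij}$. A vector field $X$ is *conformal* if $\mathcal L_X\mu_i=c(X)\mu_i$ for a constant $c(X)$. It is *exact* if $\iota_X\mu_i=d\eta_i$ for forms satisfying $\eta_i=a_{ij}\eta_j$. *Twisted symplectic forms* $(\omega_i)$, and their conformal and exact fields, are defined in the same way. The exact fields have finite codimension among the conformal ones, because de Rham cohomology with values in a flat line bundle is finite-dimensional.

**Theorem 1.1.** *Let $\Gamma$ be a closed subgroup of $\operatorname{Diff}(M)$ and*
$$\mathfrak h:=\{X\in\mathfrak g:\exp(\mathbb RX)\subseteq\Gamma\}.$$
*Assume that the group generated by $\exp(\mathfrak h)$ acts transitively on $M^{(2)}$. Then one of the following holds.*

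(a) *$\mathfrak h$ has finite dimension.*

(b) *$\mathfrak h=\mathfrak g$.*

(c) *$\mathfrak h$ is the Lie algebra of all contact vector fields of a contact structure on $M$.*

(d) *$n\geq 3$, and for some twisted volume form, $\mathfrak h$ consists of conformal fields and contains all exact fields.*

(e) *For some twisted symplectic form, $\mathfrak h$ consists of conformal fields and contains all exact fields.*

**Remark 1.2.** The theorem applies to $\Gamma=\overline{G_S}$ whenever $G_S$ is transitive on $M^{(2)}$. By [11], $\Gamma$ contains every isotopy generated by time-dependent fields in $\mathfrak h$; thus $\Gamma\supseteq\operatorname{Diff}(M)_0$ in case (b). The groups in case (a) were classified by Tits, and none is transitive on $M^{(4)}$ (see 2.4).

If $M$ is simply connected, twisted forms can be rescaled to ordinary forms, and conformal fields are exact. For a symmetric system on such a manifold which can steer four points, $\mathfrak h$ is therefore precisely the algebra of all vector fields, or of all contact, divergence-free or symplectic ones.

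For a vector subspace $\mathfrak l\subseteq\mathfrak g$, consider two rank conditions.

(R1) The evaluation map $\mathfrak l\to T_xM\times T_yM$ is surjective for all $x\neq y$.

(R2) At some point of $M$, every $2$-jet of a vector field is attained by an element of $\mathfrak l$.

**Theorem 1.3.** *For each $S\subseteq\mathfrak g$, the following conditions are equivalent.*

(a) *$G_S$ is dense in $\operatorname{Diff}(M)_0$.*

(b) *$G_S$ is transitive on $M^{(2)}$ and has an open orbit in the bundle of second order frames of $M$.*

(c) *$G_S$ is transitive on $M^{(4)}$, the elements of $S$ have no common invariant contact structure, and there is no twisted volume form for which they are all conformal.*

*These conditions hold if $\operatorname{Lie}(S)$ satisfies* (R1) *and* (R2). *If $M$ and the elements of $S$ are real analytic, they are equivalent to* (R1) *and* (R2) *for $\operatorname{Lie}(S)$, and also to the density of $\operatorname{Lie}(S)$ in $\mathfrak g$.*

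The last assertion is a Stone–Weierstrass theorem for Lie algebras of analytic vector fields. Since the criterion is finite-dimensional, it is robust.

**Theorem 1.4.** *Let $r\geq2$. The set of $(X_1,\dots,X_r)\in\mathfrak g^r$ whose flows generate a dense subgroup of $\operatorname{Diff}(M)_0$ is open in the $C^3$-topology and dense in the $C^\infty$-topology.*

Thus, for a generic pair $X,Y$, the system $\dot x=u(t)X(x)+v(t)Y(x)$ with two scalar controls approximates every diffeomorphism isotopic to the identity, with all derivatives. Theorem 1.1 also applies to some systems with drift. The next one was studied in dimensions two and three by Agrachev and Kazandjian [2].

**Proposition 1.5.** *Let $f$ be a divergence-free vector field on the torus $\mathbb T^n$. Assume that, for each $0\ne z\in\mathbb T^n$, the vectors $f(a+z)-f(a)$, $a\in\mathbb T^n$, span $\mathbb R^n$. Then the closure of the reachable set of $\dot x=f(x)+u(t)$, $u(t)\in\mathbb R^n$, is a group. Its Lie algebra consists either of all divergence-free fields, or of all fields preserving some constant symplectic form.*

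We now compare these results with earlier work. Agrachev and Caponigro [1] proved exact controllability on $\operatorname{Diff}(M)_0$ when the given fields may be multiplied by arbitrary functions of the state. No such module structure is available here. Agrachev and Sarychev [4] showed that generic systems control finite ensembles of points (see also [6]); for diffeomorphisms they need an additional approximation hypothesis on the Lie algebra. Particular generating families have been treated by separate computations, from Lukatskii [18] to the recent papers [2] and [15]. For homeomorphisms of the circle, Giblin and Markovic [9] have a classification in the spirit of Theorem 1.1. We know of no earlier necessary and sufficient criterion like Theorem 1.3.

Cartan's classification [5] of primitive infinite Lie algebras determines the possible Taylor series of the elements of $\mathfrak h$ at a point. The problem is that a closed space of vector fields can contain all admissible jets and still be small. We overcome this in three steps.

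1. Averages of flows act on $\mathfrak h$ as semiclassical pseudodifferential operators. By double transitivity, their symbols separate the nonzero covectors.
2. If $\mathfrak h$ is infinite-dimensional, it therefore contains oscillating fields concentrated near a single covector.
3. A linear functional annihilating $\mathfrak h$ annihilates the brackets of these fields. In the limit, this gives a pointwise equation for the functional.

The averages in step 1 are modelled on the operator calculus of the orbit method, as in Nelson and Venkatesh [20]. Characteristic covectors appear in the algebraic proof of Cartan's theorem by Guillemin, Quillen and Sternberg [13]. Producing slow motions from brackets of fast modes is a familiar device in control theory (see, e.g., [3]). Our method gives neither exact reachability nor rates of approximation, and it uses the compactness of $M$.

## 2 Preliminaries and notation

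**2.1.** Let $\Gamma$ and $\mathfrak h$ be as in Theorem 1.1, without the transitivity assumption. By the Trotter formula [10, Theorem I] and the continuity of $\exp$, the set $\mathfrak h$ is a closed vector subspace of $\mathfrak g$. It is invariant under $\Gamma$, and hence a Lie subalgebra. We write $G:=G_{\mathfrak h}$ and let $G_p$ be the stabilizer of $p\in M$. We set
$$\mathfrak h_p:=\{X\in\mathfrak h:X(p)=0\},\qquad \mathfrak a_p:=\{DX(p):X\in\mathfrak h_p\}\subseteq\operatorname{End}(T_pM).$$

**2.2.** (Orbit theorem [24].) The orbits of the group generated by a family of complete vector fields are immersed submanifolds. Their tangent spaces are spanned by the transforms of these fields under the group. Thus, in Theorem 1.1, the hypothesis implies (R1) for $\mathfrak h$.

**2.3.** (Cartan's classification over $\mathbb R$; see [19], [23], and the realization theorem in [14].) Let $L$ be an infinite-dimensional closed Lie algebra of formal vector fields on $\mathbb R^n$ whose values at $0$ span $\mathbb R^n$. Assume that $L_0:=\{X\in L:X(0)=0\}$ is a maximal subalgebra. Then, in suitable formal coordinates, one of the following holds.

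- (W) $L$ is the algebra of all formal vector fields.
- (K) $L$ is the algebra of all formal contact fields of the standard contact structure.
- (S) $n\ge3$, and $L$ is the algebra of all formal fields of zero divergence, or of constant divergence.
- (H) $L$ is the algebra of all formal fields preserving the standard symplectic form, either exactly or up to a constant factor.
- (C) $n$ is even and $L$ consists of holomorphic formal fields on $\mathbb C^{n/2}$.

**2.4.** If $\dim\mathfrak h<\infty$, then $G$ is a connected Lie group acting smoothly [21]. If it is transitive on $M^{(2)}$, then it is a group of projective transformations of a projective space, or a simple group of real rank one acting on its boundary sphere ([25]; see also [17]). Such an action preserves collinearity or cross ratios, so it is not transitive on $M^{(4)}$.

**2.5.** We recall some semiclassical analysis from [26]. Vector bundles are complexified when necessary. We fix metrics, connections and a positive density, and write $\langle\cdot,\cdot\rangle$ for $L^2$-products and fibre products.

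Let $\Psi$ be the class of families $A=(A_h)_{0<h\le h_0}$ of operators between bundles with the following properties. Their kernels are smooth, and are $O(h^\infty)$ off the diagonal. In charts they have the form $a(x,-ih\partial_x;h)$, where $a\sim\sum_jh^ja_j$ is a Schwartz function of $\xi$, smoothly in $x$.

The principal symbol $\sigma(A)=a_0$ is globally defined on $T^*M$. If it vanishes, then $h^{-1}A\in\Psi$. The class $\Psi$ is closed under products, under adjoints, and under composition with $h^kJ$ for differential operators $J$ of order $k$. Principal symbols respect these operations.

**2.6.** (Semiclassical measures; see [8] and [26, Chapter 5].) Let $h_k\to0$, and let $v_k$ be sections of a bundle $E$ with $\|v_k\|_{L^2}=1$ and $h_k\|v_k\|_{H^1}$ bounded. After passage to a subsequence, there are a probability measure $\nu$ on $T^*M$ and a measurable field $Q$ of positive semidefinite endomorphisms of trace $1$ such that
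$$\langle A_{h_k}v_k,v_k\rangle\to\int\operatorname{tr}(\sigma(A)Q)\,d\nu\qquad\text{for all }A\in\Psi .$$

## 3 Invariant structures

In Sections 3–6, we assume that $\mathfrak h$ is as in Theorem 1.1 and that $\dim\mathfrak h=\infty$. Fix $p\in M$. Since $G$ is transitive and preserves $\mathfrak h$, what we prove at $p$ holds at every point.

Let $F\to M$ be a fibre bundle to which diffeomorphisms lift naturally, such as a Grassmann bundle or a bundle of connections. Call $f\in F_p$ *fixed* if the lifts of all $X\in\mathfrak h_p$ vanish at $f$.

**Lemma 3.1.** *If $f\in F_p$ is fixed, then near each point of $M$ there is an $\mathfrak h$-invariant smooth section of $F$ with values in $Gf$. Near $p$, it can be chosen through $f$. If $f$ is the only fixed point in $F_p$, there is a global invariant section.*

**Proof.** At $f$, the lifts of $\mathfrak h$ span a space which projects isomorphically onto $T_pM$. The analogous statement holds at every point of $Gf$. By 2.2, the projection $Gf\to M$ is a surjective local diffeomorphism, and its local inverses are invariant sections. As $G_p$ permutes the fixed points, the projection is injective if there is only one. $\square$

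Let $\mathcal D$ be a locally defined $\mathfrak h$-invariant distribution. Suppose that $X,Y\in\mathfrak h$ agree at $x$ with sections $X',Y'$ of $\mathcal D$. Expanding the identity $[X-X',Y-Y'](x)=0$ gives
$$[X',Y'](x)\equiv-[X,Y](x)\pmod{\mathcal D_x}.\tag{1}$$

Let $L$ be the closure, in the formal topology, of the algebra of Taylor series at $p$ of the elements of $\mathfrak h$.

**Lemma 3.2.** *$L$ satisfies the hypotheses of* 2.3.

**Proof.** Suppose that $\dim L<\infty$. For some $k$, the $(k+1)$-jet at $p$ of an element of $\mathfrak h$ is then determined by its $k$-jet. By homogeneity, the jets of $\mathfrak h$ of a given order form a smooth vector bundle, and $j^{k+1}X$ is the image of $j^kX$ under a fixed bundle map. Hence $j^kX$ satisfies a linear ordinary differential equation along each curve. So $X\mapsto j^kX(p)$ is injective on $\mathfrak h$, a contradiction.

Next, suppose that $L_0$ is not maximal. Then $\{X\in\mathfrak h:X(p)\in D\}$ is a subalgebra for some subspace $0\neq D\subsetneq T_pM$. This subspace is $\mathfrak a_p$-invariant. Lemma 3.1 extends it to an invariant distribution $\mathcal D$ near $p$, whose fibres are $G$-translates of $D$. By (1), $\mathcal D$ is integrable. Each $X\in\mathfrak h_p$ preserves the foliation and vanishes at $p$, so it is tangent to the local leaf through $p$. This contradicts (R1) for $p$ and another point of that leaf. $\square$

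**Proposition 3.3.** *One of the following holds.*

(W) *All jets of vector fields at $p$ are attained by $\mathfrak h$.*

(K) *$\mathfrak h$ preserves a contact structure $\mathcal C$, and every proper $\mathfrak a_p$-invariant subspace of $T_pM$ lies in $\mathcal C_p$.*

(S) *$n\geq3$, $\mathfrak h$ is conformal for a twisted volume form, and $\mathfrak a_p\supseteq\mathfrak{sl}(T_pM)$.*

(H) *$\mathfrak h$ is conformal for a twisted symplectic form, and $\mathfrak a_p\supseteq\mathfrak{sp}(T_pM)$.*

**Proof.** We go through the list in 2.3. Type (W) requires no argument.

For type (C), $\mathfrak a_p$ commutes with a complex structure on $T_pM$. By Lemma 3.1, each point has a neighbourhood with an $\mathfrak h$-invariant almost complex structure $I$. The operator $X\mapsto\mathcal L_XI$ has symbol $a\mapsto Ia\otimes\xi-a\otimes(\xi\circ I)$, which is injective for real $\xi\neq0$. Interior elliptic estimates and compactness give $\|X\|_{H^1}\le C\|X\|_{L^2}$ on $\mathfrak h$. By Rellich's theorem, $\dim\mathfrak h<\infty$. So this type does not occur.

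For type (K), let $D\subseteq T_pM$ be the contact hyperplane. The algebra $\mathfrak a_p$ contains all linear maps $T_pM\to D$ vanishing on $D$. (In Darboux coordinates $x_j,y_j,z$, use the contact Hamiltonians $zx_j$ and $zy_j$.) Hence every proper invariant subspace lies in $D$, and $D$ is the only invariant hyperplane. Lemma 3.1 extends it to a global invariant distribution $\mathcal C$. By (1), the curvature form of $\mathcal C$ at $p$ is that of the formal contact structure. Thus $\mathcal C$ is contact at $p$, and hence everywhere.

For types (S) and (H), the standard formal density defines a flat formal connection on the density bundle, invariant under $L$. Its value at $p$ is a fixed point in the bundle of connections. It is the only one, since $\mathfrak a_p$ annihilates no nonzero covector. We obtain a global invariant connection $\nabla$.

The Taylor series of $\nabla$ differs from the formal connection by an $L$-invariant formal $1$-form vanishing at $0$. Differentiating its lowest order term along elements of $L$ shows that this form is zero. So $\nabla$ is flat at $p$, and hence everywhere. Choose local volume forms $\mu_i$ with $|\mu_i|$ parallel. They define a twisted volume form for which $\mathfrak h$ is conformal.

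For type (H), $\Lambda^2T_p^*M$ also contains a unique $\mathfrak a_p$-invariant line. It extends to an invariant line bundle, whose nonzero elements are nondegenerate. Choose local sections $\omega_i$ with $|\omega_i^{n/2}|$ parallel. Their ratios are locally constant, and $\mathcal L_X\omega_i$ is a constant multiple of $\omega_i$ for $X\in\mathfrak h$. The multiple is zero if $X\in\mathfrak h_x$ and $DX(x)\in\mathfrak{sp}(T_xM)$. Hence $d\omega_i(x)$ is invariant under the symplectic group, which contains $-\operatorname{id}$. Thus $d\omega_i=0$. $\square$

## 4 Averages of flows

For $X\in\mathfrak h$, define $P_X\colon T^*M\to\mathbb R$ by $P_X(x,\xi):=\xi(X(x))$. Condition (R1) implies:
$$\text{if }\rho\neq\rho'\text{ in }T^*M\text{ and }\rho\text{ is a nonzero covector, then }P_X(\rho)\ne P_X(\rho')\text{ for some }X\in\mathfrak h.\tag{2}$$

Let $X_1,\dots,X_d\in\mathfrak h$ span every tangent space. Then $P:=(P_{X_1},\dots,P_{X_d})\colon T^*M\to\mathbb R^d$ is proper. For $t\in\mathbb R^d$, put $\phi_t:=\exp(\sum_jt_jX_j)\in G$.

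A *$G$-bundle* is a vector bundle $E\to M$ on which $G$ acts by bundle maps, such that the action of each such family $\phi_t$ is smooth in $t$. In a chart and a local frame,
$$(\phi_t^*u)(x)=A(x,t)\,u(\phi_t(x)),\qquad A(x,t)=1+\sum_jt_jB_j(x)+O(|t|^2).$$
If $X_j(q)=0$, then $B_j(q)$ is the endomorphism $u(q)\mapsto(\mathcal L_{X_j}u)(q)$ of $E_q$. We call it the *action of $X_j$ on $E_q$*. The trivial line bundle, with $A=1$, is called the *scalar bundle*.

Fix $\chi\in C_c^\infty(\mathbb R^d,\mathbb R)$ with small support and $\chi=1$ near $0$. For $\Phi\in C_c^\infty(\mathbb R^d)$, write $\Phi(s)=\int\check\Phi(t)e^{is\cdot t}dt$ and define
$$\operatorname{Op}_h(\Phi)u:=\int\check\Phi(t)\,\chi(ht)\,\phi_{ht}^*u\;dt .$$
This operator preserves every closed $G$-invariant complex subspace of $C^\infty(M,E)$.

**Lemma 4.1.** *We have $\operatorname{Op}(\Phi)\in\Psi$. All terms $a_j$ of its local symbol are supported in $P^{-1}(\operatorname{supp}\Phi)$, and*
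$$a_0=\Phi\circ P,\qquad a_1=a_1^{\rm sc}-i\sum_j(\partial_j\Phi\circ P)\,B_j,\tag{3}$$
*where $a_1^{\rm sc}$ is the corresponding term for the scalar bundle.*

**Proof.** Work in a chart on which, after renumbering, $X_1,\dots,X_n$ form a frame. Write $t=(t',t'')\in\mathbb R^n\times\mathbb R^{d-n}$. The map $t\mapsto(\phi_t(x)-x,t'')$ is a diffeomorphism near $0$. Its inverse has the form $\zeta\mapsto N(x,\zeta)\zeta$, with a smooth invertible matrix $N$. Substitute $t=N(x,h\zeta)\zeta$, where $\zeta=(z,t'')$. We get
$$\operatorname{Op}_h(\Phi)u(x)=\int K(x,z;h)\,u(x+hz)\,dz,\qquad K(x,z;h)=\int\check\Phi\big(N(x,h\zeta)\zeta\big)\,C(x,h\zeta)\,dt'',$$
where $C$ is smooth and compactly supported in its second argument. On the support of the integrand, $|N(x,h\zeta)\zeta|$ is comparable to $|\zeta|$. As $\check\Phi$ is a Schwartz function, so is $K(x,\cdot\,;h)$, smoothly in $x$ and $h\geq0$. Hence $\operatorname{Op}(\Phi)\in\Psi$. Its symbol is
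$$a(x,\xi;h)=\int\check\Phi(t)\,\chi(ht)\,A(x,ht)\,e^{i\xi\cdot(\phi_{ht}(x)-x)/h}\,dt .$$
The phase equals $P(x,\xi)\cdot t+O(h)$. Each Taylor coefficient in $h$ is thus an integral of $\check\Phi(t)e^{iP\cdot t}$ against a polynomial in $t$, that is, a combination of derivatives of $\Phi$ at $P(x,\xi)$. The first two coefficients are given by (3). $\square$

For a subspace $\mathcal H\subseteq C^\infty(M,E)$, let $\mathcal H^\perp$ be the space of *smooth* $E^*$-valued densities $w$ such that $\int w(u)=0$ for all $u\in\mathcal H$.

**Lemma 4.2.** *If $\mathcal H$ is closed and $G$-invariant, then it contains every section annihilated by $\mathcal H^\perp$.*

**Proof.** If $u\notin\mathcal H$, the Hahn–Banach theorem gives a distribution $w$ vanishing on $\mathcal H$ but not on $u$. Let $\Phi$ be real and even, with $\Phi(0)=1$. Then $\operatorname{Op}_h(\Phi)$ is a real operator with smooth kernel, so $w\circ\operatorname{Op}_h(\Phi)\in\mathcal H^\perp$. This functional is nonzero on $u$ for small $h$, because $\operatorname{Op}_h(\Phi)u\to u$ in $C^\infty$. $\square$

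The operators $\operatorname{Op}(\Phi)$ have scalar principal symbols. We obtain matrix symbols by choosing $\Phi$ to vanish on the image of $P$.

**Lemma 4.3.** *Let $\rho=(q,\xi)$ with $\xi\neq0$, and assume that $\mathfrak a_q\supseteq\mathfrak{sl}(T_qM)$. Let $X\in\mathfrak h_q$ satisfy $\xi\circ DX(q)=0$. Then there are $X_1,\dots,X_d$ and $\Phi,\Phi_1,\Phi_2$ such that*
$$T^X:=ih^{-1}\operatorname{Op}(\Phi)-\operatorname{Op}(\Phi_1)-h\operatorname{Op}(\Phi_2)$$
*has the following properties. On every $G$-bundle $E$, it belongs to $\Psi$, and $\sigma(T^X)(\rho)$ is the action of $X$ on $E_q$. On the scalar bundle, it belongs to $h^2\Psi$.*

**Proof.** In coordinates,
$$dP_Y(\rho)=Y(q)\cdot d\xi+(\xi\circ DY(q))\cdot dx .$$
By transitivity and the assumption on $\mathfrak a_q$, these differentials span the cotangent space at $\rho$ as $Y$ ranges over $\mathfrak h$. Moreover, $dP_X(\rho)=0$.

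Put $X_1:=X$. Choose $X_2,\dots,X_{2n+1}\in\mathfrak h$ such that their functions $P_{X_j}$ are coordinates on a neighbourhood $O$ of $\rho$. Add fields until the family spans every tangent space. The set $P^{-1}(P(\rho))\setminus\{\rho\}$ is then compact. By (2), it becomes empty after we add finitely many further fields. As $P$ is proper, $P^{-1}(W)\subseteq O$ for every small open neighbourhood $W$ of $P(\rho)$.

Consequently, every smooth function supported in the preimage of a compact subset of $W$ has the form $\Phi'\circ P$ with $\Phi'\in C_c^\infty(W)$. Indeed, express it in the above coordinates and multiply by a cutoff function.

On $O$ we have $P_{X_1}=F(P_{X_2},\dots,P_{X_{2n+1}})$, where $dF$ vanishes at the point corresponding to $\rho$. Set
$$\Phi(s):=\big(s_1-F(s_2,\dots,s_{2n+1})\big)\chi_0(s),$$
where $\chi_0\in C_c^\infty(W)$ equals $1$ near $P(\rho)$. Then $\Phi\circ P=0$ and $d\Phi(P(\rho))=ds_1$.

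On the scalar bundle, $ih^{-1}\operatorname{Op}(\Phi)$ thus belongs to $\Psi$. By the support statement in Lemma 4.1, its principal symbol is $\Phi_1\circ P$ for some $\Phi_1\in C_c^\infty(W)$. In the same way, the principal symbol of $h^{-1}\big(ih^{-1}\operatorname{Op}(\Phi)-\operatorname{Op}(\Phi_1)\big)$ has the form $\Phi_2\circ P$. Hence $T^X\in h^2\Psi$ on the scalar bundle. On $E$, formula (3) now gives $\sigma(T^X)=\sum_j(\partial_j\Phi\circ P)B_j$, whose value at $\rho$ is $B_1(q)$. $\square$

## 5 Characteristic covectors of invariant subspaces

Let $E$ be a $G$-bundle and $\mathcal H\subseteq C^\infty(M,E)$ a closed, $G$-invariant subspace of infinite dimension. Write $\mathcal H_{\mathbb C}$ for its complexification.

**Proposition 5.1.** *There are $\rho=(q,\xi)$ with $\xi\ne0$ and vectors $e_1,\dots,e_r\in E_q\otimes\mathbb C$, not all zero, with the following property. If $C\in\Psi$ and $\langle C_hu,v\rangle=0$ for all $u,v\in\mathcal H_{\mathbb C}$ and all $h$, then*
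$$\sum_l\langle\sigma(C)(\rho)e_l,e_l\rangle=0 .$$

**Proof.** Let $\mathcal H^1$ be the closure of $\mathcal H_{\mathbb C}$ in the Sobolev space $H^1$. It embeds compactly in $L^2$. The spectral theorem provides $v_k\in\mathcal H^1$ with $\|v_k\|_{L^2}=1$, and $h_k\to0$, such that
$$\langle u,v_k\rangle_{H^1}=h_k^{-2}\langle u,v_k\rangle\qquad\text{for all }u\in\mathcal H^1 .$$
Hence $h_k\|v_k\|_{H^1}=1$ and
$$|\langle u,v_k\rangle|\le h_k\|u\|_{H^1}\qquad\text{for all }u\in\mathcal H^1.\tag{4}$$
Let $\nu$ and $Q$ be as in 2.6.

We first show that the zero section is $\nu$-null. Given $\varepsilon>0$, choose $0\le\Phi\le1$ with $\Phi(0)=1$ such that $|\xi|\le\varepsilon$ on the support of $\Phi\circ P$. Since $\operatorname{Op}_{h_k}(\Phi)$ is smoothing and preserves $\mathcal H_{\mathbb C}$, we have $\operatorname{Op}_{h_k}(\Phi)v_k\in\mathcal H_{\mathbb C}$. Insert this section in (4) and let $k\to\infty$:
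$$\int\Phi\circ P\,d\nu\le\Big(\int|\xi|^2(\Phi\circ P)^2\,d\nu\Big)^{1/2}\le\varepsilon .$$
So the zero section has measure at most $\varepsilon$.

Now let $C$ be as in the statement. By continuity, $\langle C_{h_k}\operatorname{Op}_{h_k}(\Phi)v_k,v_k\rangle=0$. Therefore
$$\int(\Phi\circ P)\operatorname{tr}(\sigma(C)Q)\,d\nu=0$$
for every spanning family $X_1,\dots,X_d$ and every $\Phi$. The real functions $\Phi\circ P$ with $\Phi(0)=0$, for all these families, form a subalgebra of $C_0(T^*M\setminus0)$. By (2), it separates points and vanishes nowhere. It is dense by the Stone–Weierstrass theorem, so $\operatorname{tr}(\sigma(C)Q)=0$ almost everywhere.

Finally, choose a nonzero covector $\rho\in\operatorname{supp}\nu$ and a local orthonormal frame of $E$. The $\nu$-averages of $Q$ over shrinking neighbourhoods of $\rho$ have a limit point $Q_0\ge0$ of trace $1$. Both $\rho$ and $Q_0$ are independent of $C$. By continuity of the symbol, $\operatorname{tr}(\sigma(C)(\rho)Q_0)=0$. It remains to write $Q_0=\sum_l\langle\cdot,e_l\rangle e_l$. $\square$

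**Corollary 5.2.** *Let $E$ be a line bundle. If $J$ is a first order differential operator on $E$ with $\langle Ju,v\rangle=0$ for all $u,v\in\mathcal H$, then its principal symbol vanishes at $\rho$.*

**Proof.** Take $C=hJ\operatorname{Op}(\Phi)$, with $\Phi(P(\rho))=1$. $\square$

## 6 Doubly transitive Lie algebras of vector fields

**Proof of Theorem 1.1.** Assume that $\dim\mathfrak h=\infty$. We treat the four cases of Proposition 3.3. In each of them, we choose a space $\mathcal H$ which is closed under brackets, and take $\rho=(q,\xi)$ and $e_1,\dots,e_r$ from Proposition 5.1. The space $\mathcal H^\perp$ is $G$-invariant, and each of its elements annihilates all brackets of elements of $\mathcal H_{\mathbb C}$.

*Case* (K). Let $n=2m+1$ and $E:=TM/\mathcal C$. Sections $f$ of $E$ correspond bijectively to contact fields $X_f$. Let $\mathcal H:=\{f:X_f\in\mathfrak h\}$.

Choose a local contact form $\alpha$ with Reeb field $R$, and put $\mu:=|\alpha\wedge(d\alpha)^m|$. Regard $f$ as the function $\alpha(X_f)$. Then $X_f=fR+\pi(df)$, where $\pi$ is a skew-symmetric map from $T^*M$ to $TM$ with image $\mathcal C$. We have
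$$\operatorname{div}_\mu X_f=(m+1)Rf,\qquad \alpha([X_f,X_k])=X_fk-kRf .$$
Write an element of $\mathcal H^\perp$ locally as $w\mu$. The density $wk\mu$ is globally defined, so its Lie derivative along $X_f$ has integral zero. For $f,k\in\mathcal H$, it follows that
$$0=-\int w\,(X_fk-kRf)\,\mu=\int\big(X_fw+(m+2)\,w\,Rf\big)\,k\,\mu .$$
The expression in the last parentheses is a first order operator applied to $f$. Its principal part is the vector field $Z_w:=(m+2)wR-\pi(dw)$.

By Corollary 5.2, $\xi(Z_w(q))=0$ for every element of $\mathcal H^\perp$. The vectors $Z_w(q)$ therefore span a proper subspace of $T_qM$. This subspace is $G_q$-invariant, since the operator depends naturally on $w\mu$. It thus lies in $\mathcal C_q$, which means that $w(q)=0$. By homogeneity, $\mathcal H^\perp=0$. Lemma 4.2 gives (c).

*Case* (H). Let $\omega_i=a_{ij}\omega_j$ and $\mu_i:=|\omega_i^{n/2}|$. Let $E$ be the dual of the line bundle spanned by the $\omega_i$; this is a $G$-bundle. Its sections are the families $f=(f_i)$ with $f_i=a_{ij}f_j$. The exact fields are the $X_f$ defined by $\iota_{X_f}\omega_i=df_i$, and $g^*X_f=X_{g^*f}$ for $g\in G$.

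The space $\mathcal H:=\{f:X_f\in\mathfrak h\}$ is closed and invariant. It is infinite-dimensional, as the exact fields in $\mathfrak h$ have finite codimension. The bracket $[X_f,X_k]$ corresponds to the section $(X_fk_i)$.

Write an element of $\mathcal H^\perp$ locally as $w_i\mu_i$, and let $X_{w_i}$ be the local Hamiltonian field of $w_i$. Integrating by parts as before, we find for $f,k\in\mathcal H$ that
$$0=\int w_i\,(X_fk_i)\,\mu_i=\int(X_{w_i}f_i)\,k_i\,\mu_i .$$
By Corollary 5.2, the vectors $X_{w_i}(q)$ span a proper invariant subspace of $T_qM$. As $\mathfrak a_q$ is irreducible, this subspace is zero. By homogeneity, all $w_i$ are locally constant.

Suppose that the given element of $\mathcal H^\perp$ is nonzero. Then it vanishes nowhere, and $w_ia_{ij}|a_{ij}|^{n/2}=w_j$. Rescaling the $\omega_i$, we can arrange that all $w_i$ equal $1$, and hence all $a_{ij}$ equal $1$. Now the constant $1$ belongs to $\mathcal H$, while $\int w_i\mu_i>0$. This is a contradiction. Thus $\mathcal H^\perp=0$, and (e) follows from Lemma 4.2.

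*Case* (S). Let $E:=TM$ and $\mathcal H:=\{X\in\mathfrak h:c(X)=0\}$. Write an element $w$ of $\mathcal H^\perp$ locally as $\beta_i\otimes|\mu_i|$, with $1$-forms $\beta_i$. The fields $u,v\in\mathcal H_{\mathbb C}$ are divergence-free, so
$$0=-\int\beta_i([u,\bar v])\,|\mu_i|=\int d\beta_i(u,\bar v)\,|\mu_i|=:\langle Ju,v\rangle ,$$
where $J$ is a bundle endomorphism.

Choose a real covector $\theta\in T_q^*M$ with $\sum_l|\theta(e_l)|^2>0$. We claim that, for each $e\in\ker\xi$, the map $e\otimes\theta$ is the symbol at $\rho$ of an operator in $\Psi$ preserving $\mathcal H_{\mathbb C}$.

If $\theta(e)=0$, then $e\otimes\theta$ is traceless and $\xi\circ(e\otimes\theta)=0$. Lemma 4.3 applies, because $X\in\mathfrak h_q$ acts on $T_qM$ as $-DX(q)$. If $\theta(e)\neq0$, use $n\ge3$ to choose $0\ne b\in\ker\xi\cap\ker\theta$. Choose also a covector $\theta'$ with $\theta'(e)=0$ and $\theta'(b)=1$. Then $e\otimes\theta=(e\otimes\theta')(b\otimes\theta)$ is a product of two maps of the first kind. This proves the claim.

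Let $T$ and $T'$ be such operators for $e,e'\in\ker\xi$. Proposition 5.1, applied to $C=T'^*JT$, gives
$$d\beta_i(q)(e,e')\sum_l|\theta(e_l)|^2=0 .$$
So $d\beta_i(q)$ vanishes on $\ker\xi$, for every $w\in\mathcal H^\perp$. The group $G$ is transitive on the nonzero covectors, and each $2$-plane lies in a hyperplane. Hence $d\beta_i=0$ everywhere.

If $u$ is exact, with $\iota_u\mu_i=d\eta_i$, then $\beta_i(u)\mu_i=-d(\beta_i\wedge\eta_i)$. The forms $\beta_i\wedge\eta_i$, with the local orientations given by $\mu_i$, define a global form with values in the orientation bundle. By Stokes' theorem, $\int w(u)=0$. Lemma 4.2 gives $u\in\mathcal H$, which proves (d).

*Case* (W). Let $E:=TM$ and $\mathcal H:=\mathfrak h$. Fix a positive density $\mu$ and write an element of $\mathcal H^\perp$ as $\beta\otimes\mu$. For $u,v\in\mathcal H_{\mathbb C}$,
$$0=\int\beta([u,\bar v])\,\mu=\int\big(\beta(u)\operatorname{div}\bar v-\beta(\bar v)\operatorname{div}u-d\beta(u,\bar v)\big)\,\mu .\tag{5}$$
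This is a form of order zero in $\hat u:=(u,\operatorname{div}u)$ and $\hat v$. We write it as $\langle J\hat u,\hat v\rangle$, where $J$ is an endomorphism of $\hat E:=TM\oplus\mathbb R$.

If $g^*\mu=j_g\mu$, then $\operatorname{div}(g^*u)=g^*\operatorname{div}u-(g^*u)(\log j_g)$. So $\hat E$ is a $G$-bundle with the action
$$g^*(u,s):=\big(g^*u,\;g^*s-(g^*u)(\log j_g)\big).$$
The map $u\mapsto\hat u$ is equivariant, and the second summand of $\hat E$ is an invariant copy of the scalar bundle.

For $X$ as in Lemma 4.3, put $\hat T^Xu:=(T^Xu,\operatorname{div}T^Xu)$. By equivariance,
$$\hat T^Xu=T^X(u,0)+(0,\,T^X\operatorname{div}u).$$
Here $T^X$ acts on $\hat E$ in the first term and on the scalar bundle in the second. The second term belongs to $h\Psi$ as an operator in $u$. Therefore $\hat T^X\in\Psi$, and
$$\sigma(\hat T^X)(\rho)\,a=-\big(DX(q)a,\;d(\operatorname{div}X)_q(a)\big).$$

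Choose $\theta$ as in the previous case, and let $e\in\ker\xi$. Since $\mathfrak h$ attains all jets, there are $X,Y\in\mathfrak h_q$ with
$$DX(q)=e\otimes\theta,\qquad DY(q)=0,\qquad d(\operatorname{div}Y)_q=\theta .$$
By (5), Proposition 5.1 applies to $C=(\hat T^Y)^*J\hat T^X$. The vector component of $\sigma(\hat T^Y)(\rho)$ vanishes, so only the first term of (5) contributes:
$$\beta_q(e)\sum_l|\theta(e_l)|^2=0 .$$
Thus $\beta_q$ vanishes on $\ker\xi$, for every element of $\mathcal H^\perp$. As $G$ is transitive on the nonzero covectors and $n\ge2$, we get $\mathcal H^\perp=0$. Lemma 4.2 gives (b). $\square$

## 7 Controllability and its stability

**Proof of Theorem 1.3.** Let $\Gamma:=\overline{G_S}$, with Lie algebra $\mathfrak h$. Let $\mathfrak l\subseteq\mathfrak h$ be the span of all $g^*X$ with $g\in G_S$ and $X\in S$. The manifolds $M^{(k)}$ are connected. The tangent space at a second order frame over $p$ is the space of $2$-jets of vector fields at $p$. By 2.2, condition (b) is therefore equivalent to (R1) and (R2) for $\mathfrak l$.

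We first show that (R1) and (R2) for $\mathfrak h$ imply (a). Theorem 1.1 applies. Its cases (c)–(e) restrict the $2$-jets at every point, and so are excluded. By (R2), $\mathfrak h$ contains fields $X$ and $Y$ with leading Taylor terms $x_1^2\partial_1$ and $x_1^2\partial_2$. Then $(\operatorname{ad}X)^kY$ has leading term $(k+1)!\,x_1^{k+2}\partial_2$, so $\dim\mathfrak h=\infty$. Hence $\mathfrak h=\mathfrak g$, and (a) holds by Remark 1.2. This proves that (b) implies (a). As $\operatorname{Lie}(S)\subseteq\mathfrak h$, it also proves the sufficiency of the rank conditions.

(c) implies (a). By 2.4, $\mathfrak h$ is infinite-dimensional. Cases (c)–(e) of Theorem 1.1 are excluded by hypothesis, since a twisted symplectic form $(\omega_i)$ gives a twisted volume form $(\omega_i^{n/2})$.

(a) implies (b) and (c). The closure of $\mathfrak l$ is nonzero and invariant under $\operatorname{Diff}(M)_0$. It is thus an ideal of $\mathfrak g$ without common zeros, and such an ideal equals $\mathfrak g$ by [22]. So $\mathfrak l$ is dense, and it maps onto the jets of any order at any finite set of points. By 2.2, we obtain (b) and the transitivity on $M^{(4)}$. If all elements of $S$ were contact, or conformal for a twisted volume form, the same would hold for $\overline{\mathfrak l}=\mathfrak g$, which is impossible.

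Finally, let $S$ be real analytic, and let $w$ be a distribution annihilating $\operatorname{Lie}(S)$. For $X\in S$ and $Y\in\operatorname{Lie}(S)$, the function $t\mapsto w(\exp(tX)^*Y)$ is analytic, with zero Taylor series at $0$. Hence it vanishes. So the closure of $\operatorname{Lie}(S)$ is $G_S$-invariant and contains $\mathfrak l$. Thus (a) implies the density of $\operatorname{Lie}(S)$, which implies (R1) and (R2). $\square$

**Proof of Theorem 1.4.** *Openness.* Suppose that $S=\{X_1,\dots,X_r\}$ satisfies the conditions of Theorem 1.3. Then $\mathfrak l$ is dense. By compactness, there are finitely many fields $Y_k=g_k^*X_{j_k}$, with $g_k\in G_S$, whose $2$-jets span at every point.

In a chart, for nearby $x\ne y$ and $e:=(y-x)/|y-x|$, the pair
$$\Big(Y_k(x),\ \frac{Y_k(y)-Y_k(x)}{|y-x|}\Big)$$
is close to $(Y_k(x),DY_k(x)e)$. The latter pairs span $\mathbb R^{2n}$. So (R1) holds for all distinct points at distance less than some $\delta>0$, and this persists under $C^1$-small perturbations of the $Y_k$. The remaining pairs of points form a compact set. After adding finitely many fields of the same form, (R1) holds robustly there as well.

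Each $g_k$ is a product of flows of the $X_j$. Keeping the times fixed, a $C^3$-small change of the $X_j$ produces a $C^2$-small change of the $Y_k$. So (R1) and (R2) persist, and Theorem 1.3 applies.

*Density.* It suffices to treat pairs $(X,Y)$. A generic pair has no common zero. At any two points $x,y$, one of the fields $X$, $Y$, $X+Y$ is then nonzero at both.

Let $(Z,Z')$ be one of $(X,Y)$, $(Y,X)$, $(X+Y,Y)$. On the set of multijets of order $4n-1$ at $(x,y)\in M^{(2)}$ with $Z(x)\neq0$ and $Z(y)\ne0$, consider the $2n\times4n$ matrix with columns
$$\big((\operatorname{ad}Z)^jZ'(x),\ (\operatorname{ad}Z)^jZ'(y)\big),\qquad 0\le j<4n .$$
For fixed $Z$, it is a surjective linear function of the jets of $Z'$, as flow box coordinates show. The multijets for which its rank is less than $2n$ thus form a finite union of submanifolds of codimension at least $2n+1>\dim M^{(2)}$. By the multijet transversality theorem [12], a residual set of pairs avoids them. For such pairs, $\operatorname{Lie}(X,Y)$ satisfies (R1).

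For (R2), fix $p$ with $X(p)\neq0$ and take coordinates with $X=\partial_1$. Let $N$ be the dimension of the space of $2$-jets at $p$. The $2$-jets of $\partial_1^{3j}Y$, $0\le j<N$, involve disjoint sets of Taylor coefficients of $Y$. So they form a basis for an open dense set of pairs. Now apply Theorem 1.3 and Baire's theorem. $\square$

**Proof of Proposition 1.5.** By [11], the closure $\Gamma$ of the reachable set is a semigroup. By the Trotter formula,
$$\mathfrak w:=\{X\in\mathfrak g:\exp([0,\infty[\,X)\subseteq\Gamma\}$$
is a closed convex cone. It contains $\varepsilon f+u$ for all $\varepsilon>0$ and $u\in\mathbb R^n$, and hence all constant fields. So $\Gamma$ contains the translations, and $\mathfrak w$ contains all translates of $f_0:=f-\int f$.

The sum of the translates of $f_0$ by the $N$-torsion points of $\mathbb T^n$ tends to $0$ in $C^\infty$ as $N\to\infty$, by the decay of the Fourier coefficients. Omitting $f_0$ itself from these sums, we see that $-f_0\in\mathfrak w$. Hence $\Gamma$ is the closure of the group generated by the translations and the flow of $f$.

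Its Lie algebra $\mathfrak h$ is divergence-free. It contains the constant fields and the translates of $f$, so it satisfies (R1) by hypothesis. In Theorem 1.1, case (b) is impossible and case (a) is excluded by 2.4. Case (c) is excluded because a translation invariant distribution is integrable.

In cases (d) and (e), the constant fields are conformal. The local volume forms are therefore constant multiples of $e^{\ell(x)}dx$, for a linear function $\ell$. Since $f$ is conformal and divergence-free, $\ell(f)$ is constant. The spanning hypothesis forces $\ell=0$. So the structure is given by the standard volume form or by a constant symplectic form, and $\mathfrak h$ preserves it. The exact fields and the constant fields span all fields preserving this form. $\square$
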